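\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\title{Gromov--Witten invariants\\ of Hitchin systems and Jacobi forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aa}{{\mathcal A}}
\newcommand{\Ee}{{\mathcal E}}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Oo}{{\mathcal O}}
\newcommand{\Rr}{{\mathcal R}}
\newcommand{\h}{{\mathfrak h}}
\newcommand{\Om}{{\Omega}}
\newcommand{\om}{{\omega}}
\newcommand{\eps}{{\varepsilon}}
\newcommand{\ev}{{\rm ev}}
\newcommand{\ch}{{\rm ch}}
\newcommand{\vir}{{\rm vir}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\Res}{{\rm Res}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Mbar}{{\overline M}_{0,2}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}

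\begin{document}
\maketitle

\begin{abstract}
We compute equivariant quantum multiplication by divisors on the moduli
space of Higgs bundles of rank $r$ on a curve of any genus, with complete
flags at $n$ points and $rn\ge4$. The answer is a sum over an affine system
of roots. The real roots contribute projective bundles inside moduli spaces
of connections, and the imaginary roots contribute Hecke operators
integrated over the curve. We deduce that the structure constants of these
operators converge and are quasi-Jacobi forms. The modular parameter is the
K\"ahler parameter of the Hitchin fibres, as the adiabatic limit of four
dimensional gauge theory suggests.
\end{abstract}


\section{Introduction}\label{sec:intro}

This paper computes the quantum differential equation of Hitchin's moduli
space $M$ of parabolic Higgs bundles, for curves of all genera and bundles
of all ranks. We show that quantum multiplication by a divisor class
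$D_\chi$ is the operator
\begin{equation}\label{eq:main}
   D_\chi*\;=\;D_\chi\smile\;+\;\hbar\sum_{\alpha>0}\inner{\alpha}{\chi}\,
   \frac{q^\alpha}{1-\sigma_\alpha q^\alpha}\,\Om_\alpha .
\end{equation}
Here $\alpha$ runs through an explicit affine system of roots,
$\sigma_\alpha$ is a sign, and $\Om_\alpha$ is an explicit Lagrangian
correspondence. We also sum the series in terms of theta functions.

The question comes from adiabatic limits. Gaio and Salamon~\cite{GS}
identified the genus zero Gromov--Witten invariants of a monotone symplectic
quotient with the invariants of a gauge theory. Their model was the work of
Dostoglou and Salamon~\cite{DS} on an infinite dimensional quotient, the
moduli space of flat connections on a surface. Hitchin's space~\cite{Hi} is
the hyperk\"ahler companion of that quotient. It is noncompact and has
$c_1=0$, so these theorems do not apply to it, and its structure constants
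are infinite series. Bershadsky, Johansen, Sadov and Vafa~\cite{BJSV} argued
that the corresponding gauge theory is ${\mathcal N}=4$ Yang--Mills theory,
whose coupling constant becomes a K\"ahler parameter in the limit. S-duality
therefore suggests that the series have modular properties. Corollary~A'
confirms this. The proof is algebro-geometric and uses neither the gauge
theory nor the limit. We first introduce the terms of~(\ref{eq:main}).

\subsection*{The Hitchin moduli space}

Let $C$ be a smooth complex projective curve of genus $g$ and let
$P=p_1+\dots+p_n$ be a reduced divisor on $C$. Fix a rank $r\ge2$ and a
degree $d$, and put
$$
   N:=r^2(g-1)+\tfrac12nr(r-1)+1 .
$$
We always assume the following.
\begin{description}
\item[(H1)] {\it $rn\ge4$, $\;2g-2+n>0$, and $N>0$.}
\end{description}
A {\bf parabolic $\lambda$-connection} is a bundle $E$ of rank $r$ and
degree $d$, with a complete flag in each fibre $E_{p_a}$, and an operator
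$\nabla:E\to E\otimes K_C(P)$ such that
$\nabla(fs)=f\nabla s+\lambda\,s\otimes df$ and the residues preserve the
flags. The graded pieces of the flags are lines $L_i$, indexed by a set $I$
with $rn$ elements. The residue acts on $L_i$ by a scalar $\xi_i$, called an
exponent. By the residue theorem, $\zeta=(\lambda,\xi)$ lies in
$$
   \h:=\Bigl\{(\lambda,\xi)\in\C\times\C^I\,\Big|\,
   \lambda d+\textstyle\sum_i\xi_i=0\Bigr\}.
$$
Stability depends on parabolic weights, which we choose generically.
\begin{description}
\item[(H2)] {\it Every semistable parabolic $\lambda$-connection is stable.}
\end{description}
The stable objects form a smooth family $\Mm\to\h$ of holomorphic symplectic
varieties $M_\zeta$ of dimension $2N$. The {\bf Hitchin moduli space} is
$M:=M_0$. The group $\C^*$ acts on $\Mm$ by scaling $\nabla$, and $\hbar$
denotes its weight on $\h$. Cohomology has complex coefficients.

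The lattice
$$
   \Lambda:=(\Z\times\Z^I)/\Z(d,1,\dots,1)
$$
is dual to $\h$ via $\inner{(e,b)}{(\lambda,\xi)}:=e\lambda+b\cdot\xi$.
Let $\Ee$ be a universal bundle. For $\chi=(\chi_0,(\chi_i))\in\h$ the class
$$
   D_\chi:=\chi_0\int_C\ch_2(\Ee)+\sum_{i\in I}\chi_i\,c_1(L_i)
   \;\in\;H^2_{\C^*}(\Mm)
$$
does not depend on the choice of $\Ee$. A complete curve in $\Mm$ has
{\bf degree} $\beta\in\Lambda$ if $D_\chi$ integrates over it to
$\inner{\beta}{\chi}$ for all $\chi$. The evaluation maps on the space
$\Mbar(M,\beta)$ of stable maps are proper. By the divisor equation, quantum
multiplication by $D_\chi$ on $H^*_{\C^*}(M)$ is given by
\begin{equation}\label{eq:product}
   D_\chi*a=D_\chi\smile a+\sum_{\beta\ne0}\inner{\beta}{\chi}\,q^\beta\,
   \ev_{2*}\bigl(\ev_1^*a\frown[\Mbar(M,\beta)]^\vir\bigr).
\end{equation}

\subsection*{Roots and correspondences}

Let $\eps_i$ be the standard basis of $\Z^I$. The {\bf real roots} are the
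following elements of $\Lambda$, where $e\in\Z$. Each comes with an integer
$k_\alpha\ge1$.
\begin{description}
\item[Type I:] $\alpha=(e,\eps_i-\eps_j)$, where $i\ne j$ belong to the same
point of $P$. Here $k_\alpha:=1$.
\item[Type II:] $\alpha=(e,\sum_{i\in S}\eps_i)$, where $S\subset I$ contains
exactly $r'$ indices for each point of $P$ and $0<r'<r$. Here
$k_\alpha:=r'(r-r')(2g-2+n)-1$.
\end{description}
Put $\sigma_\alpha:=(-1)^{k_\alpha+1}$. The {\bf imaginary roots} are the
nonzero integer multiples of $\delta:=(-1,0)$, and $\sigma_{m\delta}:=1$.
Fix a generic real point $\theta\in\h$ such that $D_\theta$ is ample, and
write $\alpha>0$ if $\inner{\alpha}{\theta}>0$. Then $\delta>0$.

A $\C^*$-invariant cycle on $M\times M$ which is proper over both factors
acts on $H^*_{\C^*}(M)$. We obtain such cycles as flat limits
$$
   \lim Z:=\lim_{s\to0}s\cdot Z
$$
of cycles $Z$ on $M_\zeta\times M_{\zeta'}$. Let $\alpha$ be a real root and
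let $\zeta$ be a very general point of the hyperplane $\alpha^\perp$. We
shall see that the complete curves in $M_\zeta$ sweep out a
$\PP^{k_\alpha}$-bundle $\PP_\alpha\to B_\alpha$ of codimension $k_\alpha$,
which may be empty. In type~I it consists of the connections whose local
monodromy is semisimple, and in type~II of the reducible connections. Define
\begin{equation}\label{eq:real}
   \Om_\alpha:=\lim\,[\PP_\alpha\times_{B_\alpha}\PP_\alpha].
\end{equation}

Now let $\zeta$ be a very general point of $\delta^\perp=\{\lambda=0\}$.
The points of $M_\zeta$ are then torsion free sheaves $F$ of rank one on
integral spectral curves $\Sigma\to C$. Let $f=\sum_\mu f_\mu z^\mu$ be a
symmetric Laurent polynomial in $z_1,\dots,z_r$, homogeneous of degree zero.
Denote by $H_f$ the closure in $M_\zeta\times M_\zeta\times C$ of the cycle
$$
   \sum_\mu f_\mu\,\bigl\{\bigl(F,\,F(\mu_1y_1+\dots+\mu_ry_r),\,x\bigr)\bigr\},
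$$
where $y_1,\dots,y_r\in\Sigma$ are the points over a general point $x\in C$.
Its limit defines the {\bf Hecke operator}
${\sf H}_f:H^*_{\C^*}(M)\to H^*_{\C^*}(M\times C)$. Define
\begin{equation}\label{eq:imaginary}
   \Om_{m\delta}:=\int_C\bigl(\hbar+c_1(K_C(P))\bigr)\,{\sf H}_{f_m},\qquad
   f_m:=\sum_{i\ne j}\bigl((z_i/z_j)^m-1\bigr).
\end{equation}

\subsection*{The main theorem}

\noindent{\bf Theorem~A}.
{\it Assume~{\rm (H1-2)}.

\smallskip
\noindent{\bf (i)} Equation~(\ref{eq:main}) holds for every $\chi\in\h$.

\smallskip
\noindent{\bf (ii)} For every real root $\alpha$ the operator
$\Om_{\alpha+j\delta}$ is a polynomial function of $j\in\Z$. The operator
$\Om_{m\delta}$ is an even polynomial in $m$ without constant term.}

\medskip
\noindent{\bf Remarks.}
{\bf (i)} The classes $D_\chi$ span $H^2(M)$ modulo products of classes of
degree one~\cite{LL}, and such products vanish on rational curves. So
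Theorem~A gives the whole small quantum connection. It does not describe
quantum multiplication by classes outside the subalgebra generated by
divisors.

\smallskip
\noindent{\bf (ii)} The complete flags are essential to the proof. We do not
treat partial flags, the case $P=\emptyset$, or the two cases $n=1$,
$r\le3$.

\smallskip
\noindent{\bf (iii)} For $g=0$, $n=4$, $r=2$ the space $M$ is an elliptic
surface with a fibre of type $\tilde D_4$, and our roots form the affine
root system of that type. The operator $\Om_\alpha$ is given by the square
of the curve class $\alpha$ when $\alpha$ is real, and by $6m^2$ times the
square of the fibre class when $\alpha=m\delta$.

\subsection*{Quantum cohomology and Jacobi forms}

Put $Q:=q^\delta$ and
$$
   \vartheta(w):=(w^{1/2}-w^{-1/2})\prod_{m\ge1}
   \frac{(1-Q^mw)(1-Q^mw^{-1})}{(1-Q^m)^2}.
$$
Define $g_k(w)$ and $G_k$ by
$$
   \sum_{k\ge0}g_k(w)\frac{x^k}{k!}
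   :=\frac1{e^x-1}-\frac{\vartheta(we^x)}{\vartheta(w)\vartheta(e^x)},\qquad
   G_k:=\sum_{m\ge1}\frac{m^{k-1}Q^m}{1-Q^m}.
$$
Up to additive constants, $g_k$ is a meromorphic quasi-Jacobi form of weight
$k+1$ and index zero, and $G_k$ is the Eisenstein series of weight $k$.

\medskip
\noindent{\bf Corollary~A'}.
{\it Assume~{\rm (H1-2)}. Every matrix entry of $D_\chi*$ is a finite
$\C[\hbar]$-linear combination of $1$, the functions
$g_k(\sigma_\alpha q^\alpha)$ for real roots $0<\alpha<\delta$, and the
series $G_k$ for even $k\ge4$. In particular the quantum connection
converges. It extends meromorphically to the region $0<|Q|<1$, with at most
simple poles along the hypersurfaces $q^\alpha=\sigma_\alpha$, where
$\alpha$ is a real root.}

\begin{proof}
The real roots fall into finitely many classes $\pm\alpha+\Z\delta$, and we
may take $0<\alpha<\delta$. The positive roots in such a class are
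$\alpha+j\delta$ for $j\ge0$ and $-\alpha+j\delta$ for $j\ge1$. By
Theorem~A we can write
$\inner{\alpha+j\delta}{\chi}\Om_{\alpha+j\delta}=\sum_kA_kj^k$, a finite
sum. Put $w:=\sigma_\alpha q^\alpha$. Since $\Om_{-\beta}=\Om_\beta$, the
class contributes to~(\ref{eq:main}) the operator
$$
   \hbar\sigma_\alpha\sum_kA_k\left(\sum_{j\ge0}\frac{j^k\,wQ^j}{1-wQ^j}
   -\sum_{j\ge1}\frac{(-j)^k\,w^{-1}Q^j}{1-w^{-1}Q^j}\right).
$$
The bracket equals $g_k(w)$, by Kronecker's identity~\cite[\S3]{Z}
$$
   \frac{\vartheta(wy)}{\vartheta(w)\vartheta(y)}
   =\frac{w}{w-1}+\frac1{y-1}-\sum_{m,j\ge1}(w^my^j-w^{-m}y^{-j})Q^{mj}.
$$
Finally, $m\Om_{m\delta}$ is a combination of $m^3,m^5,\dots$, so the
imaginary roots contribute a combination of $G_4,G_6,\dots$
\end{proof}

S-duality should also give an action of ${\rm SL}_2(\Z)$ on the quantum
connection itself. This stronger statement is not proved here.

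\subsection*{Outline of the proof of Theorem~A}

The term of degree $\beta$ in~(\ref{eq:product}) is governed by a Lagrangian
cycle $L_\beta$ on $M\times M$. It is the limit of a cycle on
$M_\zeta\times M_\zeta$, for any $\zeta\in\beta^\perp$. The proof rests on
three theorems, which are stated in Section~\ref{sec:limits}.

If $\beta$ is not a multiple of $\delta$ we can take $\lambda=1$. Curves are
then contracted by the monodromy map, and Theorem~B classifies them. The
class $\delta$ forces $\lambda=0$, where rational curves lie in compactified
Jacobians of arbitrarily singular spectral curves. Theorem~C shows that only
spectral curves with a single node contribute. It identifies their
contribution with the divisor, on a Hecke correspondence, along which two
eigenvalues of the Higgs field collide. Theorem~D shows that Schlesinger
transformations and Hecke operators act unipotently on equivariant
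cohomology, and this gives assertion~(ii).

The deformation argument is due to Braverman, Maulik and
Okounkov~\cite{BMO}, who proved a formula of the shape~(\ref{eq:main}), with
finitely many roots, for the Springer resolution. Such formulae are also
known for Hilbert schemes of the plane~\cite{OPa}, hypertoric
varieties~\cite{MS}, and quiver varieties~\cite{MO}. All these spaces
resolve affine cones, and Hitchin's space does not. The closest earlier
result is that of Oberdieck and Pixton~\cite{OPi}. They found quasi-Jacobi
forms of index zero in the quantum cohomology of Hilbert schemes of elliptic
surfaces. For Hitchin systems themselves, Nesterov~\cite{Ne} related genus
one quasimap invariants to S-duality, and Jiang and Tseng~\cite{JT} studied
the reduced two-point operators and gave conditional criteria for their
compatibility with the Fourier--Mukai transform.

Our dimension count for Hecke correspondences is modelled on Yun's global
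Springer theory~\cite{Yu}. Polynomial behaviour of Hecke operators plays a
central role in~\cite{HMMS}, although we do not use that result. The
resummed connection in Corollary~A' has the form of the elliptic KZB
connection of~\cite{CEE}.

Section~\ref{sec:connections} collects facts about parabolic connections.
Sections~\ref{sec:spectral} and~\ref{sec:hecke} prepare the proofs of
Theorems~C and~D. The appendices recall standard facts about isotropic
cycles and reduced classes.


\section{Parabolic connections}\label{sec:connections}

We use the following known properties of $\Mm$. For (M1) see
\cite{Yo,IIS,In,Al}. Property (M2) is Langton's theorem for
$\lambda$-connections~\cite{Yo,Si,La}. For (M3) see~\cite{Yo,HR}.
\begin{description}
\item[(M1)] $\Mm$ is quasi-projective and smooth over $\h$, and it carries a
nondegenerate relative $2$-form $\om$. It is polarized by a product of
determinant line bundles, whose class has the form $D_\theta$.
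\item[(M2)] Let $R$ be a discrete valuation ring with fraction field $K$.
Consider a $K$-point of $\Mm$ whose image in $\h$ is defined over $R$. It
extends over $R$, after a finite base change, if and only if the generic
stalk of $E$ contains a $\nabla$-invariant lattice over the local ring of
$C_R$ at the generic point of the closed fibre.
\item[(M3)] Over $\{\lambda=0\}$ the Hitchin map, given by the characteristic
polynomial of $\nabla$, is proper. The module $H^*_{\C^*}(M)$ is free of
finite rank over $\C[\hbar]$. If $\ell\subset\{\lambda=0\}$ is a line through
the origin, then restriction $H^*(\Mm|_\ell)\to H^*(M_\zeta)$ is an
isomorphism for every $\zeta\in\ell$.
\end{description}
On a smooth Hitchin fibre $D_\chi$ restricts to $-\chi_0$ times the theta
class. This is why $\delta>0$.

Call two geometric points of $\Mm$ {\bf related} if they have the same
$\lambda$ and their restrictions to the generic point of $C$ have isomorphic
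semisimplifications. Two points on a connected complete curve in $\Mm$ are
related. For $\lambda=0$ this holds because the characteristic polynomial is
constant along the curve. For $\lambda\ne0$ it holds because the traces of
the monodromy are constant and the connections have regular singularities.

\begin{lemma}\label{le:proper}
Let $W\subset\Mm\times\Mm$ be a constructible set of related pairs which lies
over the graph of a linear automorphism of $\h$. Then the closure of $W$ is
proper over both factors.
\end{lemma}

\begin{proof}
It suffices to check the valuative criterion for $K$-points $(x,x')$ of $W$.
Suppose $x$ extends. Then its generic stalk has an invariant lattice, and so
do its composition factors. After a finite base change these are also the
composition factors of $x'$. So $x'$ has a block triangular connection matrix
with integral diagonal blocks. Conjugating by powers of a uniformizer of $R$
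makes the other blocks integral. Hence $x'$ extends, by~(M2).
\end{proof}

\begin{lemma}\label{le:residue}
The morphism $\Mbar(\Mm,\beta)\to\h$ factors scheme-theoretically through
the hyperplane $\beta^\perp$.
\end{lemma}

\begin{proof}
Write the Atiyah class of $\Ee$ as $a_C+a_\Mm$, according to the splitting of
$\Om^1_{C\times\Mm}$. The existence of $\nabla$ says that $-\lambda a_C$ is
the image of $\Res\,\nabla$ under the boundary map of
$0\to K_C\to K_C(P)\to\Oo_P\to0$, tensored with the endomorphisms of $\Ee$.
The trace of this identity is $\lambda d+\sum\xi_i=0$. Now multiply by
$a_\Mm$ before taking the trace and integrating over $C$. The residue at
$p_a$ and the Atiyah class of $\Ee_{p_a}$ both preserve the flag, so we
obtain
$$
   \lambda\int_C\ch_2(\Ee)+\sum_i\xi_i\,c_1(L_i)=0
   \qquad\mbox{in }H^1(\Mm,\Om^1_\Mm).
$$
Here $\lambda$ and $\xi_i$ are functions on $\Mm$. Pull this back to a family
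of stable maps over any scheme and integrate over the fibres. The result is
that the function $\inner{\beta}{\zeta}$ vanishes on that scheme.
\end{proof}

We recall two elementary {\bf moves}. The flag at $p_a$ amounts to a chain of
invariant lattices $\cdots\subset E_j\subset E_{j+1}\subset\cdots$ with
$E_{j+r}=E_j(p_a)$. The exponents on the successive quotients satisfy
$\xi_{a,j+r}=\xi_{a,j}-\lambda$. The first move shifts the numbering of the
chain, and changes the degree by one. The second move applies when two
adjacent exponents differ. It exchanges them, by replacing the lattice
between them with the only other invariant one. Neither move changes the
connection on $C\setminus P$.


\section{Limits of Gromov--Witten cycles}\label{sec:limits}

Let $\beta\ne0$ and let $W_\beta\subset\Mm\times\Mm$ be the image of
$\Mbar(\Mm,\beta)$. By Lemma~\ref{le:proper}, the curves of degree $\beta$
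which meet a compact set stay in a compact set. Hence both evaluation maps
are proper and $W_\beta$ is closed. A holomorphic $2$-form on a family of
trees of rational curves is pulled back from the base of the family. Hence
each fibre $W_{\beta,\zeta}$ is isotropic in the sense of
Appendix~\ref{app:isotropic}, and has dimension at most $2N$.

The canonical bundle of $\Mm$ is trivial, so $\Mbar(\Mm,\beta)$ has virtual
dimension $2N+\dim\beta^\perp$. By Lemma~\ref{le:residue} it is a stack over
$\beta^\perp$. For $\zeta\in\beta^\perp$ let $\zeta^!$ denote the Gysin map
of the inclusion $\{\zeta\}\to\beta^\perp$, and define
$$
   L_{\beta,\zeta}:=(\ev_1,\ev_2)_*\,\zeta^![\Mbar(\Mm,\beta)]^\vir,\qquad
   L_\beta:=L_{\beta,0}.
$$
These are cycles of dimension $2N$. The class $\zeta^![\Mbar(\Mm,\beta)]^\vir$
is the virtual class for the target $\Mm|_{\ell'}$, where $\ell'$ is any line
through $\zeta$ transverse to $\beta^\perp$. By Lemma~\ref{le:residue} this
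target has the same stack of stable maps as $M_\zeta$. So the class is the
reduced class of $\Mbar(M_\zeta,\beta)$, as defined in
Appendix~\ref{app:reduced}.

\begin{proposition}\label{prop:limit}
For every $\zeta\in\beta^\perp$ we have $L_\beta=\lim L_{\beta,\zeta}$.
Moreover,
$$
   (\ev_1,\ev_2)_*[\Mbar(M,\beta)]^\vir=\hbar\,L_\beta
$$
as equivariant classes.
\end{proposition}

\begin{proof}
The first assertion holds because Gysin maps commute with specialization
along the line $\C\zeta$. The virtual class of $\Mbar(M,\beta)$ is the Gysin
pullback of that of $\Mbar(\Mm,\beta)$ along $\{0\}\to\beta^\perp\to\h$. The
stack lies over $\beta^\perp$, so pullback along $\beta^\perp\to\h$ is
multiplication by the Euler class $\hbar$ of the normal bundle. The remaining
pullback pushes forward to an equivariant class of dimension $2N$ on
$W_{\beta,0}$. By Lemma~\ref{le:isotropic}~(iii) it is the class of the
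cycle $L_\beta$.
\end{proof}

\noindent{\bf Theorem~B}.
{\it Let $\beta\notin\Z\delta$ and let $\zeta\in\beta^\perp$ be very general.

\smallskip
\noindent{\bf (a)} If $\beta$ is not proportional to a real root, then
$M_\zeta$ contains no complete curve.

\smallskip
\noindent{\bf (b)} Let $\beta$ be proportional to a real root $\alpha>0$.
Then $M_\zeta$ contains a closed submanifold $\PP_\alpha$ of codimension
$k_\alpha$, which is a $\PP^{k_\alpha}$-bundle over a smooth variety
$B_\alpha$. Two distinct points of $M_\zeta$ have the same semisimplified
monodromy if and only if they lie in one fibre of this bundle. Lines in the
fibres have degree $\alpha$.

\smallskip
\noindent{\bf (c)} For every real root $\alpha>0$ and every $m\ge1$ we have
$L_{m\alpha}=m^{-1}\sigma_\alpha^{m-1}\,\Om_\alpha$.}

\bigskip
\noindent{\bf Theorem~C}.
{\it For every $m\ge1$ we have, as operators on $H^*_{\C^*}(M)$,}
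$$
   L_{m\delta}=\sum_{kl=m}\frac1k\,\Om_{l\delta}.
$$

\noindent{\bf Theorem~D}.
{\it
{\bf (a)} For every real root $\alpha$ there is a unipotent automorphism $T$
of $H^*_{\C^*}(M)$ such that $\Om_{\alpha+j\delta}=T^j\Om_\alpha T^{-j}$ for
all $j\in\Z$.

\smallskip
\noindent{\bf (b)} There is an integer $k$ such that ${\sf H}_f=0$ whenever
$f$ vanishes to order $k$ at $z=(1,\dots,1)$.}


\section{Proof of Theorem~B}\label{sec:B}

We may assume $\lambda=1$. The only elements of $\Lambda$ which vanish at
$\zeta$ are those proportional to $\beta$. Modulo constants, the vector
$\eps_i-\eps_j$ takes three values, because $rn\ge3$, while
$\sum_{i\in S}\eps_i$ takes two. It follows that real roots are primitive,
and that two of them are proportional only if they agree up to sign. In
type~II, changing the sign replaces $(e,S)$ by $(d-e,I\setminus S)$.

We use two observations. First, a proper nonzero subrepresentation of the
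monodromy determines an invariant subbundle. If it has degree $e$ and
exponents $(\xi_i)_{i\in S}$, then $e+\sum_{i\in S}\xi_i=0$. So all
monodromies are irreducible unless a root of type~II vanishes at $\zeta$.
Second, suppose no root of type~I vanishes at $\zeta$. Then the exponents at
each point are distinct modulo $\Z$. So $(E,\nabla)$ is the Deligne extension
of its monodromy, and the flags are determined by the residues.

\medskip
\noindent{\bf Step~1.} {\it We prove~(a).}

\medskip
\noindent
By the two observations, a point of $M_\zeta$ is determined by the traces of
its monodromy. These are holomorphic functions, so there is no complete
curve.

\medskip
\noindent{\bf Step~2.} {\it We prove~(b) in type~I.}

\medskip
\noindent
All connections are irreducible, and hence stable. So the moves of
Section~\ref{sec:connections} are isomorphisms of moduli spaces. In the
sequence of exponents at the relevant point $p_a$ exactly one pair of
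entries coincides, up to translation by the period. By exchanging unequal
neighbours and renumbering, we can arrange that $\xi_{a,1}=\xi_{a,2}$.

Now no two exponents at a point of $P$ differ by a nonzero integer. So
$(E,\nabla)$ is again determined by its monodromy. So are the flags, except
for the line in the two dimensional generalized eigenspace of $\xi_{a,1}$.
This line is unique unless the residue is scalar on that space, and then it
is arbitrary. Thus $\PP_\alpha$ is a $\PP^1$-bundle over the moduli space
$B_\alpha$ of irreducible connections with semisimple residues and the given
exponents. This space is smooth of dimension $2N-2$, or empty.

On a fibre, the two line bundles $L_i$ and $L_j$ singled out by $\alpha$ have
degrees $1$ and $-1$ in some order, and the others are trivial. The moves
only permute these bundles. By Lemma~\ref{le:residue} the fibre therefore has
degree $\pm\alpha$, and ampleness of $D_\theta$ fixes the sign.

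\medskip
\noindent{\bf Step~3.} {\it We prove~(b) in type~II.}

\medskip
\noindent
Every proper invariant subbundle has type $(e,S)$ or $(d-e,I\setminus S)$.
Neither $S$ nor its complement contains the other. So a reducible connection
has exactly two composition factors, one of each type. The parabolic slope
of a factor depends only on its type. By~(H2) one factor $A$ has smaller
slope than the other factor $A'$. The connection is stable if and only if it
is a nonsplit extension $0\to A\to E\to A'\to0$.

Let $B_\alpha$ be the product of the moduli spaces of $A$ and of $A'$. Both
consist of irreducible connections, and $B_\alpha$ is smooth of dimension
$2N-2k_\alpha$. The local system of homomorphisms from $A'$ to $A$ on
$C\setminus P$ has no sections. Hence
$$
   \dim{\rm Ext}^1(A',A)=r'(r-r')(2g-2+n)=k_\alpha+1 .
$$
The projectivized extension spaces form the bundle $\PP_\alpha\to B_\alpha$.
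It is the relative Quot scheme of subconnections of the type of $A$, so it is
proper over $M_\zeta$. It is embedded, because $A\subset E$ is unique and
${\rm Hom}(A,A')=0$. On a line the universal bundle is an extension of
$A'\boxtimes\Oo$ by $A\boxtimes\Oo(1)$. So the degree of the line is the type
of $A$, which is $\pm\alpha$ and hence $\alpha$.

\medskip
\noindent{\bf Step~4.} {\it We prove~(c).}

\medskip
\noindent
Write $k=k_\alpha$. The restriction of $\om$ to $\PP_\alpha$ is pulled back
from $B_\alpha$. Since the codimension is $k$, the form $\om$ identifies the
normal bundle of $\PP_\alpha$ with the relative cotangent bundle. The bundle
$\Om^1_{\PP^k}\subset\Oo(-1)^{k+1}$ has no sections along a nonconstant
stable map. So $\Mbar(M_\zeta,m\alpha)$ has the same points and tangent
spaces as its smooth closed substack of maps to the fibres of $\PP_\alpha$,
and the two stacks agree.

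The reduced class is therefore the Euler class of an obstruction bundle. By
the Euler sequence, over a point of $B_\alpha$ this bundle has the $K$-class
$$
   -R\pi_*f^*(\Om^1_{\PP^k}\oplus\Oo)=R^1\pi_*f^*\Oo(-1)^{k+1}.
$$
The variety $\PP_\alpha\times_{B_\alpha}\PP_\alpha$ has dimension $2N$ and
supports $L_{m\alpha,\zeta}$. Its multiplicity in this cycle is
$$
   \int_{\Mbar(\PP^k,m)}\ev_1^*[{\rm pt}]\;\ev_2^*[{\rm pt}]\;
   e\bigl(R^1\pi_*f^*\Oo(-1)^{k+1}\bigr)=\frac{(-1)^{(m-1)(k+1)}}{m},
$$
by the multiple cover formula~\cite[Theorem~3.1]{LLW}. Now apply
Proposition~\ref{prop:limit}. The case $m=1$ also shows that $\Om_\alpha$ is
isotropic and independent of $\zeta$. \qed


\section{Spectral curves}\label{sec:spectral}

In this section and the next two, $\zeta=(0,\xi)$ is a very general point of
$\delta^\perp$. Let $Y$ be the total space of $K_C(P)$. The characteristic
polynomial of a point of $M_\zeta$ defines a curve $\Sigma\subset Y$ of
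arithmetic genus $N$. It meets the fibres over $P$ transversally, in $rn$
points prescribed by $\xi$. It is integral, since a proper component would
give a relation $\sum_{i\in S}\xi_i=0$. These curves form an affine space
$\Aa$ of dimension $N$, and $M_\zeta\to\Aa$ is their relative compactified
Jacobian~\cite{BNR,LM}. Its fibres have dimension $N$~\cite{AIK}. We write
$\tilde\Sigma$ for the normalization of $\Sigma$, and
$\nu(\Sigma):=N-g(\tilde\Sigma)$.

\begin{lemma}\label{le:severi}
Let $V\subset\Aa$ be an irreducible subvariety whose general member has
$\nu(\Sigma)=\nu$. Then $\dim V\le N-\nu$. If equality holds, then the
general member is nodal, and no branch at a node is tangent to a fibre of
$Y$.
\end{lemma}

\begin{proof}
This is Zariski's argument, as in~\cite[\S2]{CH}. Since $\xi$ is very
general, $V$ lies in a general fibre of an irreducible family $\tilde V$ of
spectral curves of geometric genus $\tilde g=N-\nu$ which dominates the space
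of exponents. Hence $\dim V\le\dim\tilde V-(rn-1)$.

At a general point, the tangent space of $\tilde V$ injects into the space of
sections of the normal sheaf of $\tilde\Sigma\to Y$ modulo torsion. The
canonical bundle of $Y$ is the pullback of $\Oo(-P)$. So this line bundle is
$K_{\tilde\Sigma}(\tilde P-R)$, where $\tilde P$ is the preimage of $P$ and
$R$ is the ramification divisor of $\tilde\Sigma\to Y$. The bundle
$K_{\tilde\Sigma}(\tilde P)$ has $\tilde g+rn-1$ independent sections. This
proves the inequality.

By~(H1) the degree of $K_{\tilde\Sigma}(\tilde P)$ is at least $2\tilde g+2$,
so its sections separate every subscheme of length three. In the case of
equality it follows that $R=0$, and that every section is tangent to
$\tilde V$. Suppose that two branches of the general member were tangent.
A section vanishing on only one of them would destroy the tangency. Likewise,
a section vanishing on exactly two of three concurrent branches would destroy
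a triple point. Finally, suppose a branch at a node were vertical. Take a
section which vanishes at both preimages of the node, to order exactly one on
that branch. It would fix the node and turn the branch. All three cases
contradict the generality of the member.
\end{proof}

Let $\Rr\subset M_\zeta\times_\Aa M_\zeta$ be the set of pairs $(F,F')$ which
are isomorphic away from those fibres of $\Sigma\to C$ that contain a
singular point.

\begin{lemma}\label{le:support}
Let $W\subset\Rr$ be an irreducible subvariety, dominating $V\subset\Aa$,
and let $\nu$ be as in Lemma~\ref{le:severi}. Then
$\dim W\le\dim V+N+\nu\le2N$. In particular, if $\dim W=2N$ then equality
holds in Lemma~\ref{le:severi}. Moreover, $W_{m\delta,\zeta}\subset\Rr$.
\end{lemma}

\begin{proof}
Pullback modulo torsion is a constructible map from the compactified Jacobian
of $\Sigma$ to $\Pic(\tilde\Sigma)$. It is equivariant for the surjection
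$\Pic^0(\Sigma)\to\Pic^0(\tilde\Sigma)$, so its fibres have dimension at most
$\nu(\Sigma)$. For $(F,F')\in\Rr$ the images of $F$ and $F'$ differ by a
divisor supported on a finite set which depends only on $\Sigma$. So, given
$F$, the sheaf $F'$ lies in a countable union of fibres. This proves the
bound.

A family of sheaves on $\Sigma$ parametrized by $\PP^1$ restricts to a line
bundle on $\Sigma^{\rm sm}\times\PP^1$. Such a line bundle is an exterior
product. This proves the last assertion.
\end{proof}

Near a nodal curve, $M_\zeta$ is described by Mumford's construction. Let $X$
be the smooth toric surface, with characters $z$ and $t$, whose rays are
spanned by the vectors $(i,1)$, $i\in\Z$. The divisor $t=0$ is an infinite
chain of $(-2)$-curves $F_i$, and $z/t^i$ is a coordinate on $F_i$.

Let $\Sigma_0\in\Aa$ have $\nu$ nodes and no other singularities. The tangent
space of $\Aa$ is the space of dualizing forms on $\Sigma_0$. Their residues
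at the nodes are arbitrary, since $\Sigma_0$ is irreducible. So there is a
polydisc $U\subset\Aa$ around $\Sigma_0$ with coordinates $t_1,\dots,t_N$, in
which the family near the $l$th node is $u_lv_l=t_l$. Let
$\varpi_1,\dots,\varpi_N$ be the relative dualizing forms which are dual to a
system of $A$-cycles beginning with the $\nu$ vanishing cycles.

\begin{proposition}[\cite{Mu,OS,Ale}]\label{prop:mumford}
The manifold $M_\zeta|_U$ is the quotient, by a free action of the period
lattice $\Z^N$, of the preimage $\tilde M$ of $U$ in
$$
   X^\nu\times(\C^*\times\C)^{N-\nu}.
$$
Tensoring with $\Oo(y-y')$ lifts to the action of the element
$\bigl(\exp2\pi i\int_{y'}^y\varpi_l\bigr)_l$ of the torus $(\C^*)^N$.
Each curve $F_i$ in the $l$th factor parametrizes the subsheaves of colength
one at the $l$th node of a fixed sheaf which is not locally free there.
\end{proposition}

Along such a curve $F_i$ the universal bundle on $C\times\PP^1$ is the kernel
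of a surjection from a constant family onto $\Oo_x\boxtimes\Oo(1)$, where
$x\notin P$. So it has $\ch_2=-1$, and $F_i$ has degree $\delta$.


\section{Hecke operators}\label{sec:hecke}

Let $\eta$ be the tautological meromorphic $1$-form on $Y$. Let
$y_1,\dots,y_k$ be points on a smooth spectral curve, and let $\mu\in\Z^k$
have sum zero. On the variety of all
$(F,F(\sum\mu_jy_j),y_1,\dots,y_k)$ the two pullbacks of the symplectic form
satisfy
\begin{equation}\label{eq:abel}
   \om'-\om=\sum_j\mu_j\,y_j^*d\eta ,
\end{equation}
for a suitable normalization of $\om$. This is the usual expression of $\om$
in separated variables~\cite{Hu,LM}. The term of a point $y_j$ which is fixed
over $P$ is zero.

Let $\ell:=\C\zeta$. Consider the tuples as above with parameter in
$\ell\setminus0$, for which $y_1,\dots,y_k$ are distinct points over a single
point $x\in C\setminus P$. Let $\Gamma_\mu$ be the normalization of the
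closure of this set in $\Mm|_\ell\times\Mm|_\ell\times Y^k$. It has dimension
$2N+2$. By~(M3) it is proper over each of the two factors $\Mm|_\ell$.

\begin{lemma}\label{le:hecke-isotropic}
Let $G$ be a component of the fibre of $\Gamma_\mu$ over $0\in\ell$.

\smallskip
\noindent{\bf (i)} Each fibre of $x:G\to C$ has isotropic image in
$M\times M$.

\smallskip
\noindent{\bf (ii)} If $\mu=(m,-m)$ and $y_1=y_2$ on $G$, then $G$ has
isotropic image in $M\times M$.
\end{lemma}

\begin{proof}
After a finite base change of $\ell$ and normalization, we may assume that
$\Gamma_\mu$ is smooth over the base at the generic point of $G$. Let $s$ be
a coordinate on the base. Equation~(\ref{eq:abel}) is an identity of relative
forms. If $G$ does not lie over $P$, both sides are regular at the generic
point of $G$. In a local coordinate $x$ we write $y_j^*\eta=w_j\,dx$, and we
obtain on $G$
$$
   \om'-\om=d\bigl(\textstyle\sum_j\mu_jw_j\bigr)\wedge dx .
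$$
This proves~(ii). It proves~(i) for the general fibre, and the other fibres
are limits of general ones (Lemma~\ref{le:isotropic}~(ii)).

Now suppose that $G$ lies over $p_a$, and let $x$ vanish there. Write
$y_j^*\eta=w_j\,dx/x$ and $x=s^bx'$, where $x'$ is a unit at the generic
point of $G$. The relative form $dx/x=dx'/x'$ is regular. The functions $w_j$
vanish on $G$, because the residues are nilpotent on $M$. Hence $\om'-\om$
vanishes on $G$, and both assertions follow.
\end{proof}

We extend ${\sf H}_f$ to an $H^*(C)$-linear endomorphism of
$H^*_{\C^*}(M\times C)$. It has degree zero. Composition of such operators
corresponds to convolution of cycles relative to $C$.

\begin{proposition}\label{prop:hecke}
The map $f\mapsto{\sf H}_f$ is a ring homomorphism.
\end{proposition}

\begin{proof}
On $H_f$ there are inclusions $F(-kx)\subset F'\subset F(kx)$ for some fixed
$k$. Indeed this holds generically, and it is a closed condition. So the
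convolution $H_f\circ H_{f'}$ is supported on triples $(F,F',x)$ such that
$F$ and $F'$ are isomorphic away from the fibre over $x$.

The triples for which $\Sigma$ has a singular point over $x$ form a set of
dimension at most $2N$, by Lemma~\ref{le:support}. For all other triples,
$F'$ is determined by $(F,x)$ up to countably many choices. Hence the support
has dimension at most $2N+1$, and every component of that dimension dominates
a component of $M_\zeta\times C$. Over a general point of $M_\zeta\times C$
the identity $H_f\circ H_{f'}=H_{ff'}$ is clear. So it holds as an identity
of cycles.

By Lemmata~\ref{le:hecke-isotropic}~(i) and~\ref{le:isotropic}~(i), the
convolution of the limits is supported on a set whose fibres over $C$ are
isotropic. This set has dimension at most $2N+1$. So the identity passes to
the limit equivariantly, by Lemma~\ref{le:isotropic}~(iii).
\end{proof}


\section{Proof of Theorem~C}\label{sec:C}

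On $X\times X$ consider the cycle
\begin{equation}\label{eq:chain}
   \sum_{i\in\Z}\,(F_{i+1}+\dots+F_{i+m})\times(F_{i+1}+\dots+F_{i+m})
   =\sum_{|i-j|<m}(m-|i-j|)\,F_i\times F_j .
\end{equation}
In the situation of Proposition~\ref{prop:mumford}, place this cycle in the
$l$th factor, take the diagonal in all other factors, and sum over
$l=1,\dots,\nu$. Divide by the diagonal action of $\Z^N$ and push forward.
This gives a cycle $Z^U_m$ on $M_\zeta|_U\times M_\zeta|_U$. Each of its
components lies over one of the divisors $t_l=0$ and dominates it.

\medskip
\noindent{\bf Step~1.} {\it Over $U$ we have
$L_{m\delta,\zeta}=\sum_{kl=m}k^{-1}Z^U_l$.}

\medskip
\noindent
Stable maps of genus zero lift to $\tilde M$. So the stack of stable maps to
$M_\zeta|_U$ is the quotient by $\Z^N$ of the stack of stable maps to
$\tilde M$. The reduced class is compatible with this covering, and its value
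on $\tilde M$ is given by Proposition~\ref{prop:An}. This proves Step~1.

\medskip

Let $\Gamma:=\Gamma_{(m,-m)}$, and let
$\rho:\Gamma\to\Mm|_\ell\times_\ell\Mm|_\ell$ be the projection. The
difference $y_1-y_2$ is a section of the pullback of $K_C(P)$ to $\Gamma$, of
weight one for $\C^*$. Let ${\rm div}(y_1-y_2)$ be its divisor, and put
$c:=r(r-1)(2g-2+n)$. Define a cycle $Z_m$ on $M_\zeta\times M_\zeta$ by
\begin{equation}\label{eq:Zm}
   \rho_*\,{\rm div}(y_1-y_2)\big|_\zeta=Z_m+c\,\Delta,
\end{equation}
where $\Delta$ is the diagonal.

\medskip
\noindent{\bf Step~2.} {\it Every component of $Z_m$ dominates a divisor in
$\Aa$ whose general member has exactly one singular point, which is a node
without vertical branch.}

\medskip
\noindent
If $y_1=y_2$ is a smooth point of $\Sigma$ then $F'=F$. If it is a singular
point then $(F,F')\in\Rr$. So $Z_m$ is supported in $\Rr$. By
Lemma~\ref{le:support}, each component dominates a family of $\nu$-nodal
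curves of dimension $N-\nu$, as in Lemma~\ref{le:severi}.

For smooth $\Sigma$ the pairs $(y_1,y_2)$ form a curve of degree $r(r-1)$
over $C$. So $y_1-y_2$ has $c$ zeros on it, and $Z_m$ has no component with
$\nu=0$.

Suppose $y_1$ and $y_2$ approach the $l$th node of a nodal curve, and join
them by a path inside the neck. For $l'\ne l$ the form $\varpi_{l'}$ is the
differential of a holomorphic function near that node, so its integral tends
to zero. The form $2\pi i\varpi_l$ is $du_l/u_l$ plus such a differential.
So the corresponding coordinate in $(\C^*)^N$ has modulus between $|t_l|$ and
$|t_l|^{-1}$, up to bounded factors. By Proposition~\ref{prop:mumford}, every
limit pair $(F,F')$ therefore lifts to two points of $\tilde M$ which differ
only in their positions on the chain in the $l$th factor. Over a family of
dimension $N-\nu$ such pairs have dimension at most $2N-\nu+1$. This excludes
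$\nu\ge2$.

\medskip
\noindent{\bf Step~3.} {\it Suppose that $\Sigma_0$ has a single node, without
vertical branch. Then $Z_m=Z_m^U$ over $U$.}

\medskip
\noindent
By the Weierstrass preparation theorem and the Morse lemma with parameters,
the family near the node is $w^2=x^2+4t$. Here $x$ is a coordinate on $C$ and
$w$ is an affine coordinate on the fibres of $Y$, both depending on the point
of $U$. Put $u:=(w+x)/2$ and $v:=(w-x)/2$, so that $uv=t$. If $y_1=(u,v)$ then
$y_2=(-v,-u)$. So $u$ and $v$, together with $t_2,\dots,t_N$, are coordinates
on the space of pairs, and $y_1-y_2$ is a unit times $u+v$.

By Proposition~\ref{prop:mumford}, tensoring with $\Oo(my_1-my_2)$ acts by
$$
   z\mapsto z'=(-u/v)^mz ,
$$
followed by an element of $(\C^*)^N$ which is holomorphic in these
coordinates and equals $1$ for $u=v=0$. That element defines an automorphism
which is the identity over $u=v=0$, and we may ignore it. We are left with
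the normalized closure of $\{(z,z',u,v)\}$ in $X\times X\times\C^2$. This is
a toric threefold with characters $u,v,z$.

The part of the divisor of $u+v$ which meets the open torus maps to the
diagonal. The other components are toric. Consider one which maps onto
$F_i\times F_j$, and put $k:=j-i$. Let $a$ and $b$ be the orders of $u$ and
$v$ along it. Both are positive, since $u+v$ and $uv$ vanish there. The
functions $z/t^i$ and $z'/t^j$ have order zero. So $a$ and $b$ are coprime
and $m(a-b)=k(a+b)$. Thus $|k|<m$, and for each such $k$ there is exactly one
divisor, with
$$
   (a,b)=\frac1h(m+k,\,m-k),\qquad h:=\gcd(m+k,m-k).
$$
The function $u+v$ vanishes along it to order $\min(a,b)=(m-|k|)/h$. Its
function field is generated by $z/t^i$ and $u^b/v^a$, and
$$
   z'/t^j=\pm\,(z/t^i)\,(u^b/v^a)^h .
$$
So it has degree $h$ over $F_i\times F_j$. The multiplicity of
$F_i\times F_j$ in $Z_m$ is therefore $m-|k|$, as in~(\ref{eq:chain}).

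\medskip
\noindent{\bf Step~4.} {\it The cycle $\lim Z_m$ acts on $H^*_{\C^*}(M)$ as
$\Om_{m\delta}$.}

\medskip
\noindent
A component of ${\rm div}(y_1-y_2)$ which lies over $0\in\ell$ has dimension
$2N+1$. Its image under $\rho$ is isotropic, by
Lemma~\ref{le:hecke-isotropic}~(ii), so it pushes forward to zero. Hence
$\rho_*{\rm div}(y_1-y_2)$ is the closure of the $\C^*$-orbit of the
cycle~(\ref{eq:Zm}). Its equivariant class is
$$
   \rho_*\bigl((\hbar+c_1(K_C(P)))\frown[\Gamma]\bigr).
$$
Apply the Gysin map of $\{0\}\to\ell$. The image of $[\Gamma]$ in
$\Mm|_\ell\times_\ell\Mm|_\ell\times C$ is the closure of the orbit of $H_f$
for $f=\sum_{i\ne j}(z_i/z_j)^m=f_m+r(r-1)$. We obtain
$$
   \lim Z_m+c=\int_C\bigl(\hbar+c_1(K_C(P))\bigr)\,
   \bigl({\sf H}_{f_m}+r(r-1)\bigr)=\Om_{m\delta}+c .
$$

\medskip
\noindent{\bf Step~5.} {\it We prove the theorem.}

\medskip
\noindent
By Lemma~\ref{le:support}, every component of $L_{m\delta,\zeta}$ lies
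generically over nodal curves. By Step~1 it therefore dominates a divisor as
in Step~2. By Steps~1, 2, and~3, the cycles $L_{m\delta,\zeta}$ and
$\sum_{kl=m}k^{-1}Z_l$ have the same multiplicity along every component of
either. So they are equal. Now apply Proposition~\ref{prop:limit} and
Step~4. \qed


\section{Proof of Theorem~D}\label{sec:D}

Let $\tau\in\Z^I$ have sum zero. It acts on $\h$ by
$\tau(\lambda,\xi):=(\lambda,\xi+\lambda\tau)$. The Schlesinger
transformation is the $\C^*$-equivariant birational automorphism of $\Mm$
which covers this map and preserves the connection on $C\setminus P$. It is a
composition of the moves of Section~\ref{sec:connections}. Let
$S_\tau\subset\Mm\times\Mm$ be the closure of its graph. By
Lemma~\ref{le:proper} it is proper over both factors. We denote by
$S_{\tau,\zeta}$ the Gysin restriction of $[S_\tau]$ to
$M_\zeta\times M_{\tau\zeta}$.

If $\zeta\in\delta^\perp$ is very general, the transformation is regular
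along $M_\zeta$. There it is the automorphism $\phi_\tau$ which twists a
sheaf on $\Sigma$ by the divisor $-\sum_i\tau_iy_i$, where $y_i$ is the point
over $P$ with residue $\xi_i$. By~(\ref{eq:abel}) it preserves $\om$.

\medskip
\noindent{\bf Step~1.} {\it The fibre of $S_\tau$ over $0\in\h$ is isotropic.}

\medskip
\noindent
The limit $G$ of the graph of $\phi_\tau$ is an isotropic subset of this
fibre, and it surjects onto the first factor $M$. The morphism
$S_\tau\to\Mm$ is proper and birational, and $\Mm$ is smooth. So its fibres
are rationally chain connected~\cite{HM}. Thus for every pair $(x,x')$ over
$0$ there is a pair $(x,x'')\in G$ such that $x''$ and $x'$ are joined by a
chain of rational curves in $M$. Hence the fibre is contained in the
countable union of $G$ and its composites with the sets $W_{\beta,0}$. These
are isotropic, by Lemma~\ref{le:isotropic}~(i).

\medskip

So $T_\tau:=S_{\tau,0}$ is a well defined cycle. It is the limit of
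$S_{\tau,\zeta}$ for every $\zeta\in\h$.

\medskip
\noindent{\bf Step~2.} {\it We have $T_\tau T_{\tau'}=T_{\tau+\tau'}$, and
$T_\tau$ is unipotent.}

\medskip
\noindent
The group law holds for the $\phi_\tau$, and it passes to the limit by
Lemma~\ref{le:isotropic}. On each Hitchin fibre, $\phi_\tau$ acts through the
connected group $\Pic^0(\Sigma)$. So it acts trivially on the higher direct
images of the constant sheaf under the Hitchin map. By the Leray spectral
sequence it acts unipotently on $H^*(M_\zeta)$. By~(M3), $T_\tau$ is
unipotent modulo $\hbar$.

Now we use the following remark. Consider an endomorphism of degree zero of a
finitely generated graded module over a finitely generated connected graded
algebra. If it is nilpotent modulo the elements of positive degree of the
algebra, then it is nilpotent in each degree, and hence nilpotent. Applying
this to $T_\tau-1$ proves Step~2.

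\medskip
\noindent{\bf Step~3.} {\it We prove~(a).}

\medskip
\noindent
Let $\alpha=(e,b)$. By~(H1) we can choose $\tau$ with $b\cdot\tau=1$. It
suffices to prove $T_\tau\Om_\alpha T_\tau^{-1}=\Om_{\alpha+\delta}$, since
the same $\tau$ serves for every $e$. Let $\zeta\in\alpha^\perp$ be very
general. Then $\tau\zeta$ is a very general point of $(\alpha+\delta)^\perp$.
Write $\PP\to B$ and $\PP'\to B$ for the two bundles of Theorem~B. Their
bases are identified by the semisimplified monodromy. We regard $[\PP]$ as a
correspondence from $B$ to $M_\zeta$, and denote its transpose by $[\PP]^t$.
With $k=k_\alpha$ we have
\begin{equation}\label{eq:PP}
   [\PP]\circ[\PP]^t=[\PP\times_B\PP],\qquad
   [\PP]^t\circ[\PP]=(-1)^k(k+1)\,\Delta_B ,
\end{equation}
because the normal bundle of $\PP$ is the relative cotangent bundle. The same
holds for $\PP'$.

Put $S:=S_{\tau,\zeta}$. By continuity it is supported on pairs with the same
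semisimplified monodromy. Such pairs form a set of dimension at most $2N$.
Specializing from a general point of $\h$ gives $S^t\circ S=\Delta$. The
cycle $S\circ[\PP]$ has the dimension of $\PP'$ and is supported on $\PP'$.
So $S\circ[\PP]=\gamma\,[\PP']$ for a locally constant function $\gamma$ on
$B$. The second equation in~(\ref{eq:PP}) gives $\gamma^2=1$. The first then
gives
$$
   S\circ[\PP\times_B\PP]\circ S^t=[\PP'\times_B\PP'].
$$
All these cycles have isotropic limits. So the identity passes to the limit,
by Lemma~\ref{le:isotropic}. Since $T_\tau^t=T_{-\tau}$, this proves~(a).

\medskip
\noindent{\bf Step~4.} {\it We prove~(b).}

\medskip
\noindent
Let $\mathfrak m$ be the ideal of all $f$ which vanish at $(1,\dots,1)$.
Reduce ${\sf H}_f$ modulo $\hbar$ and $H^{>0}(C)$. By~(M3) the result is the
action on $H^*(M_\zeta)$ of the fibre of $H_f$ over $p_1\in C$, where
$\zeta\in\delta^\perp$ is very general. All spectral curves are unramified
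over $p_1$. So this operator is obtained by substituting the commuting
unipotent automorphisms $\phi_\tau$ for the monomials of $f$. It is nilpotent
when $f\in\mathfrak m$. By the remark in Step~2, ${\sf H}_f$ is then
nilpotent.

The ideal $\mathfrak m$ is finitely generated. Hence, by
Proposition~\ref{prop:hecke}, some power of $\mathfrak m$ acts by zero. By
the Artin--Rees lemma, that power contains every symmetric $f$ which vanishes
to sufficiently high order at $(1,\dots,1)$. \qed


\section{Proof of Theorem~A}\label{sec:A}

By~(\ref{eq:product}) and Proposition~\ref{prop:limit},
$$
   D_\chi*\;=\;D_\chi\smile\;+\;\hbar\sum_{\beta\ne0}
   \inner{\beta}{\chi}\,q^\beta L_\beta .
$$
By Theorem~B, the cycle $L_\beta$ vanishes unless $\beta$ is a positive
multiple of $\delta$ or of a real root $\alpha>0$. The multiples of $\alpha$
contribute
$$
   \sum_{m\ge1}\inner{m\alpha}{\chi}\,q^{m\alpha}\,
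   \frac{\sigma_\alpha^{m-1}}m\,\Om_\alpha
   =\inner{\alpha}{\chi}\frac{q^\alpha}{1-\sigma_\alpha q^\alpha}\,\Om_\alpha .
$$
By Theorem~C, the multiples of $\delta$ contribute
$$
   \sum_{k,l\ge1}\inner{kl\delta}{\chi}\,q^{kl\delta}\,\frac1k\,\Om_{l\delta}
   =\sum_{l\ge1}\inner{l\delta}{\chi}\frac{q^{l\delta}}{1-q^{l\delta}}\,
   \Om_{l\delta}.
$$
This proves~(i).

The powers $T^j$ of a unipotent operator are polynomial in $j$. So the first
assertion of~(ii) follows from Theorem~D~(a). By Theorem~D~(b), the operator
${\sf H}_f$ is a linear function of a fixed finite jet of $f$ at
$(1,\dots,1)$. In the coordinates $x_i=\log z_i$ we have
$$
   f_m=\sum_{k\ge1}\frac{m^{2k}}{(2k)!}\sum_{i\ne j}(x_i-x_j)^{2k}.
$$
Hence ${\sf H}_{f_m}$ is an even polynomial in $m$ without constant term.
By~(\ref{eq:imaginary}), so is $\Om_{m\delta}$. \qed


\appendix

\section{Isotropic correspondences}\label{app:isotropic}

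A constructible subset of $M_\zeta\times M_{\zeta'}$ is {\bf isotropic} if
the two pullbacks $\om$ and $\om'$ of the symplectic form agree on a dense
open smooth subset of it. Such a set has dimension at most $2N$.

\begin{lemma}\label{le:isotropic}
{\bf (i)} Subvarieties of isotropic sets are isotropic. So is the
set-theoretic composite of two isotropic correspondences.

\smallskip
\noindent{\bf (ii)} A flat limit of isotropic subvarieties along a curve is
isotropic.

\smallskip
\noindent{\bf (iii)} If $W$ is a $\C^*$-variety of dimension at most $k$, then
the equivariant and the ordinary Chow groups of $W$ in dimension $k$ both
equal the group of $k$-cycles.
\end{lemma}

\begin{proof}
The first assertion of~(i) is~\cite[Proposition~1.3.30]{CG}. For the second,
apply it to the images of a component of the fibre product of the two
correspondences. For~(ii), make a finite base change and normalize. The
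family is then smooth at the generic points of the special fibre, and the
relative form $\om'-\om$ vanishes there by continuity. Assertion~(iii) holds
because the irreducible components of $W$ are invariant and there are no
relations in the top dimension.
\end{proof}

Specialization commutes with proper pushforward and with Gysin
maps~\cite[\S20.3]{F}, and hence with convolution. Suppose an identity holds
between convolutions of cycles whose limits are isotropic. By~(i) it
specializes to an identity of cycles on $M\times M$. By~(iii) it is then also
an identity of operators on $H^*_{\C^*}(M)$.


\section{Reduced classes}\label{app:reduced}

Consider a stack of stable maps of genus zero to a smooth quasi-projective
variety. Let $T^\vir$ be its virtual tangent class and $c_F$ its Fulton
class. We call the component of dimension ${\rm rank}\,T^\vir+1$ of
$$
   c(T^\vir)^{-1}\frown c_F
$$
the {\bf reduced class}. By Siebert's formula~\cite{Sie}, it is the virtual
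class of every perfect obstruction theory with a global resolution and with
tangent class $T^\vir+\Oo$. In particular it agrees with the reduced class
of~\cite{OPa,Ma,BMO} when the target is holomorphic symplectic.

The formula involves only normal cones and Chern classes. So, as a class in
Borel--Moore homology, the reduced class depends only on the underlying
complex analytic data. It is compatible with restriction to analytic open
subsets of the target, and with passage to unramified coverings of them.

\begin{proposition}\label{prop:An}
For the target $X^\nu\times(\C^*\times\C)^{N-\nu}$, the image of the reduced
class under $(\ev_1,\ev_2)$ vanishes unless the curve class is $kA$, where
$k\ge1$ and $A=F_i+\dots+F_j$ is a chain in one of the factors $X$. In that
case it is $k^{-1}[A\times A]$ times the diagonal of the other factors.
\end{proposition}

\begin{proof}
A connected compact curve in $X$ lies in an open subset isomorphic to the
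resolution of a singularity of type $A$. So this is Maulik's
computation~\cite[Theorem~1.1]{Ma}, together with the vanishing of the
reduced class on a product when two factors carry nonzero
degree~\cite{OPa}. Both statements also follow from the argument of
Sections~\ref{sec:limits} and~\ref{sec:B}, applied to the product of the
simultaneous resolutions, as in~\cite{BMO}. The fibre over a very general
point of $\beta^\perp$ contains no complete curve unless $\beta$ is a
multiple of a root $A$ of one factor. In that case this factor contains a
single $(-2)$-curve, whose limit is $A$.
\end{proof}


\end{document}
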